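\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\iu{\mathrm{i}}
\def\E{\mathrm{e}}
\def\Odr{\mathcal{O}}
\def\Oi{\mathcal{O}(R^{-\infty})}
\def\Kc{\mathcal{K}}
\def\wM{\widetilde{M}}
\def\wf{\widetilde{f}}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\allowdisplaybreaks

\title{\textbf{On finite-gap periodic Schr\"odinger operators in
dimensions three and higher}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger operator with a real smooth periodic
potential in dimension $d\geqslant3$. We prove that its complex Fermi
variety at a single energy has finite total curvature if and only if the
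potential is a sum of one-dimensional finite-gap potentials in mutually
orthogonal directions. The same potentials are the only ones for which the
Bloch variety, or at least one Fermi variety, is algebraic. Thus Lam\'e's
equation has no non-trivial real smooth analogue in these dimensions, and,
in contrast to the plane, there is none even at one energy level.
\end{abstract}

\section{Introduction}

A one-dimensional periodic Schr\"odinger operator has finitely many
spectral gaps exactly when its Bloch solutions are parametrized by an
algebraic curve. The quasi-momentum is then an abelian integral on this
curve, and the potential is expressed in theta functions (see, for
instance, \cite{IM}, \cite{DMN}). The oldest example is Lam\'e's equation.

The question of which multi-dimensional operators behave in the same way
goes back to the beginning of the finite-gap theory. In the plane the
answer depends on whether one looks at all energies or at one. Feldman,
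Kn\"orrer and Trubowitz \cite{FKT} proved that a real potential which is
finite-gap at all energies, in the sense that its Bloch variety can be
compactified, is a sum of one-dimensional finite-gap potentials in
perpendicular directions. At one energy there is a rich theory, started by
Dubrovin, Krichever and Novikov \cite{DKN} and by Veselov and Novikov
\cite{VN}, and the potentials with a Fermi curve of finite genus are dense
\cite{Kr}.

Much less is known for $d\geqslant3$. The Bloch solutions of the elliptic
Calogero--Moser operators with integer couplings are parametrized by
algebraic varieties \cite{CEO}, but these potentials are singular or
non-real. For $d=3$ the behaviour of the Fermi surface at infinity in the
rational directions was described in \cite{BKT} and applied to the
isospectrality problem. The irreducibility of the Bloch variety in every
dimension is the subject of the recent paper \cite{Li}. As far as we know,
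it has remained open whether real smooth non-separable finite-gap
potentials exist for $d\geqslant3$, either at all energies or at one.

We show that they do not. Our hypothesis is weaker than algebraicity and
involves no compactification. We assume only that one Fermi variety has
finite total curvature, that is, that its Gauss map has finite degree on
average. This degree is a substitute for the genus of the Fermi curve. The
lattice, the dimension $d\geqslant3$ and the size of the potential are
arbitrary, and the energy may be complex.

Each vector $s$ of the dual lattice corresponds to an intersection of two
sheets of the free Fermi variety, which the potential may open into a
handle. The main step of the proof is a dichotomy for long vectors $s$.
Either the handle carries a fixed amount of curvature, however thin it is,
or the two sheets still cross along a chain of domains going to infinity.
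For $d=2$ the intersection consists of two points and there is no such
chain, which explains why the plane is exceptional.

Several ingredients come from earlier work. The appearance of Hill
operators at infinity is the basis of the directional compactification
\cite{KT}, \cite{BKT}. The plan of reducing the potential to finitely many
directions by Borg's theorem and then using a quadratic relation between
its Fourier coefficients follows \cite{FKT}; a similar relation occurs in
classical mechanics \cite{KoT}. Our identity (\ref{6.5}) is a locus
equation in the sense of \cite{CFV}, and we exploit it by an extremal
argument like Kelly's proof of the Sylvester--Gallai theorem.

The results are stated in the next section. The third section contains
auxiliary lemmas. In the fourth section we reduce the equation of the Fermi
variety near a handle to a $2\times2$ determinant, and in the fifth we
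estimate the curvature of an open handle. The theorems are proved in the
sixth and seventh sections, and the last section contains examples.

\section{Formulation of the problem and the main results}

Let $d\geqslant3$, let $\Gamma$ be a lattice in $\RR^d$, and let
$\Lambda:=\{b: b\cdot\Gamma\subset2\pi\ZZ\}$ be the dual lattice. On
$\CC^d$ the product $a\cdot b$ is bilinear, $a^2:=a\cdot a$, and $|a|$ is
the Hermitian norm. We consider the operator $-\Delta+V$, where
\begin{equation*}
V(x)=\sum_{b\in\Lambda}V_b\,\E^{\iu b\cdot x}
\end{equation*}
is real and infinitely differentiable.

The \emph{Fermi variety} $F_\lambda$, $\lambda\in\CC$, is the set of
$k\in\CC^d/\Lambda$ for which the equation $(-\Delta+V)\psi=\lambda\psi$
has a solution $\psi\not\equiv0$ with $\Gamma$-periodic
$\E^{-\iu k\cdot x}\psi$. The \emph{Bloch variety} is the set of the pairs
$(k,\lambda)$ with $k\in F_\lambda$. Both are analytic hypersurfaces
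\cite{Ku}.

Near a regular point, $F_\lambda$ is given by an equation $f=0$ with
$\nabla f\neq0$, and the \emph{Gauss map} is
$G(k):=[\nabla f(k)]\in\CC P^{d-1}$. Let $\mu$ be the Fubini--Study volume
form of total mass one. The \emph{total curvature} of $F_\lambda$ is
\begin{equation*}
\Kc(\lambda):=\int_{F_\lambda^{\rm reg}}G^*\mu\in[0,+\infty].
\end{equation*}
By the area formula, this is the mean over the directions $[a]$ of the
number of non-degenerate zeros of the form $a\cdot dk$ on
$F_\lambda^{\rm reg}$.

We call $F_\lambda$ \emph{algebraic} if there are a smooth quasi-projective
variety $Y$ of pure dimension $d-1$, possibly disconnected, and a
holomorphic map $\pi:Y\to F_\lambda$ with image of full measure such that
the forms $\pi^*dk_j$ are rational. In other words, the quasi-momenta are
abelian integrals on $Y$. For the Bloch variety the definition is the same,
with $\dim Y=d$ and with $\lambda\circ\pi$ a rational function.

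A real smooth periodic function $v$ on $\RR$ is a \emph{finite-gap
potential} if the spectrum of $-\frac{d^2}{dt^2}+v$ has finitely many gaps.
Our main result is the following.

\begin{theorem}\label{th1}
Suppose that $\Kc(\lambda)<\infty$ for some $\lambda\in\CC$. Then
\begin{equation}\label{2.1}
V(x)=c+\sum_{j=1}^Nv_j(n_j\cdot x),\qquad 0\leqslant N\leqslant d,
\end{equation}
where $c\in\RR$, the vectors $n_j$ are orthonormal, and $v_j$ are
non-constant finite-gap potentials.
\end{theorem}

\begin{theorem}\label{th2}
The following conditions are equivalent.
\begin{enumerate}
\item[(1)] The potential has the form (\ref{2.1}).
\item[(2)] The Bloch variety is algebraic.
\item[(3)] The variety $F_\lambda$ is algebraic for every $\lambda\in\CC$.
\item[(4)] The variety $F_\lambda$ is algebraic for some $\lambda\in\CC$.
\item[(5)] The total curvature $\Kc(\lambda)$ is finite for some
$\lambda\in\CC$.
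\end{enumerate}
\end{theorem}

\begin{remark}
For $d=2$ condition (4) does not imply (1), as the potentials of \cite{VN},
\cite{Kr} show. The reality of $V$ cannot be dropped either (see
Section~8).
\end{remark}

\begin{remark}
In \cite{FKT} the finite-gap property is defined by means of an analytic
compactification. Theorem~\ref{th1} applies to every compactification of
the normalized Fermi variety to which the Gauss map extends
meromorphically. We make no claim about compactifications without this
property.
\end{remark}

\section{Auxiliary statements}

In Sections 3--6 the number $\lambda$ is fixed. Shifting it, we assume that
$V_0=0$. In terms of Fourier coefficients, $k\in F_\lambda$ if and only if
the operator
\begin{equation*}
A=A(k):=P+V,\qquad (P\psi)_b=P_b\psi_b,\quad P_b:=(k+b)^2-\lambda,\quad
(V\psi)_b=\sum_aV_{b-a}\psi_a,
\end{equation*}
has a non-trivial kernel in $\ell^2(\Lambda)$. By $\delta_b$ we denote the
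standard basis, and we set $W:=1+2\sum_b|V_b|$.

For $S\subset\Lambda$ let $A_S$ be the compression of $A$ to $\ell^2(S)$.
It has compact resolvent, so it is invertible if it is injective. If $S$ is
finite, $S\cap S'=\emptyset$, and $A_{S'}$ is invertible, we introduce the
Schur complement
\begin{equation*}
M(S,S'):=A_S-V_{SS'}A_{S'}^{-1}V_{S'S},
\end{equation*}
where $V_{SS'}$, $V_{S'S}$ are blocks of $V$. This matrix is invertible if
and only if $A_{S\cup S'}$ is, and then its inverse is a block of
$A_{S\cup S'}^{-1}$.

\begin{lemma}\label{lm3.1}
Let $|P_b|\geqslant W$ for all $b\in S$. Then $A_S$ is invertible,
$\|A_S^{-1}\psi\|\leqslant2\|P^{-1}\psi\|$, and for each $n$ the entries of
$A_S^{-1}$ satisfy $|(A_S^{-1})_{ab}|\leqslant C_n(1+|a-b|)^{-n}$ with
$C_n$ independent of $k$ and $S$.
\end{lemma}

\begin{proof}
We have $A_S^{-1}=\sum_{j\geqslant0}(-P^{-1}V_{SS})^jP^{-1}$, which gives
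the first estimate. The entries are majorized by
$\sum_jW^{-j-1}|V|^{*j}_{a-b}$, where $|V|^{*j}$ is the convolution power
of the sequence $|V_b|$. It remains to note that
$\sum_b|b|^n|V|^{*j}_b\leqslant j^n(W/2)^{j-1}\sum_b|b|^n|V_b|$.
\end{proof}

\begin{lemma}\label{lm3.2}
Let $h$ be holomorphic in the ball $|z|<10$ in $\CC^m$, $|h|\leqslant1$,
and $|h(z_*)|\geqslant\beta>0$ at a point with $|z_*|\leqslant1$. Then for
$0<r<1$ there are at most $Cr^{2-2m}$ balls of radius $2r$ such that
$|h|\geqslant C^{-1}r^C$ at all points of the unit ball outside them. Here
$C$ depends only on $m$ and $\beta$.
\end{lemma}

\begin{proof}
By Jensen's formula, on each complex line through $z_*$ the function $h$
has at most $C$ zeros in the disc $|z-z_*|<6$. Dividing by the Blaschke
product and using Harnack's inequality, we get $|h(z)|\geqslant C^{-1}r^C$
if $|z|\leqslant1$ and the distance from $z$ to $h^{-1}(0)$ is at least
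$r$.

Jensen's formula averaged over the lines shows that the
$(2m-2)$-dimensional volume of $h^{-1}(0)\cap\{|z-z_*|<5\}$ is at most $C$.
By Lelong's inequality \cite[\S15]{Ch}, the volume of $h^{-1}(0)$ in a ball
of radius $r/2$ centred at a zero is at least $c\,r^{2m-2}$. Hence a
maximal $r$-separated subset of $h^{-1}(0)\cap\{|z|\leqslant2\}$ has at
most $Cr^{2-2m}$ points. We take them as the centres.
\end{proof}

\begin{lemma}\label{lm3.3}
Let $h$ be holomorphic in a ball of radius $2r$ in $\CC^m$,
$|h|\leqslant1$, and let $t>0$. Then
$|\nabla h|\leqslant tr^{-1}|h|^{7/8}$ in the concentric ball of radius
$r$, outside a subset of relative measure at most $C(m)t^{-2}$.
\end{lemma}

\begin{proof}
We may assume that $h\not\equiv0$. The function $|h|^{1/4}$ is subharmonic,
and outside the zeros of $h$ its Laplacian is
$\frac1{16}|h|^{-7/4}|\nabla h|^2$. Integrating against a cut-off function,
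we see that the mean of this expression over the smaller ball is at most
$Cr^{-2}$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Reduction to a $2\times2$ matrix}

In this and the next section $s\in\Lambda$ is a sufficiently long vector.
The letters $c$, $C$, $K$ denote positive constants depending only on
$\Gamma$, $V$, $\lambda$, and $o(1)$ tends to zero as $|s|\to\infty$
uniformly in all other parameters. The symbol $\Oi$ stands for a quantity
bounded by $C_nR^{-n}$ for each $n$, with the same uniformity. We put
$m:=d-2$.

Let $a_\perp$ be the component of $a\in\RR^d$ orthogonal to $s$. The areas
of the non-degenerate lattice parallelograms are bounded below, so
\begin{equation}\label{4.1}
|a_\perp|\geqslant c/|s|\quad\text{if }a\in\Lambda,\ a_\perp\neq0.
\end{equation}
We call a real unit vector $\omega\perp s$ \emph{admissible} if
\begin{equation*}
|\omega\cdot a|\geqslant\gamma|a_\perp||a|^{-d-1}\quad\text{for all }
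a\in\Lambda\setminus\{0\}.
\end{equation*}
For a given $a$ this fails on a part of the sphere of relative measure at
most $C\gamma|a|^{-d-1}$. We fix $\gamma>0$, independent of $s$, so that at
least half of the sphere is admissible.

Consider a triple $(s,\omega,\xi)$, where $\omega$ is admissible,
$\xi\in\RR^d$ is orthogonal to $s$ and $\omega$, and $|\xi|\geqslant|s|$.
We denote
\begin{equation*}
R:=|\xi|,\qquad\rho:=R^{9/10},\qquad L:=R^{\frac1{20(d+1)}},\qquad
r:=R^{-3d}.
\end{equation*}
Let $U$ be the ball $|z-\xi|<\rho$ in the space
$Z:=\{z\in\CC^d: z\cdot s=z\cdot\omega=0\}\cong\CC^m$, and let $jU$ be the
concentric ball of radius $j\rho$. For $z\in4U$ and $y=(y_1,y_2)\in\CC^2$,
$|y|<2$, we put
\begin{gather*}
k:=\zeta+\Big(\frac{y_2-y_1}{2|s|^2}-\frac12\Big)s,\\
\zeta:=z+\iu\omega\Big(z^2+\frac{|s|^2}4-\lambda-\frac{y_1+y_2}2+
\frac{(y_2-y_1)^2}{4|s|^2}\Big)^{1/2},
\end{gather*}
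with the principal branch of the root. Then $P_0=y_1$, $P_s=y_2$, and $z$
is the projection of $k$ on $Z$. Thus $(y,z)$ are holomorphic coordinates,
given by formulas that do not involve $\xi$. For $e\in\Lambda$ we have
\begin{equation}\label{4.2}
P_e=2\zeta\cdot e+q_e,\qquad
q_e:=e\cdot(e-s)+y_1+(y_2-y_1)\frac{e\cdot s}{|s|^2}.
\end{equation}
Moreover, $\zeta\cdot s=0$ and
\begin{equation}\label{4.3}
\zeta=\xi+\iu\omega\sqrt{R^2+|s|^2/4}+\Odr(\rho).
\end{equation}
Since $\rho$ is much smaller than $RL^{-d-1}=R^{19/20}$, admissibility
yields
\begin{equation}\label{4.4}
|\IM\zeta\cdot a|\geqslant cR|a_\perp||a|^{-d-1}\geqslant
cR^{19/20}|a_\perp|,\qquad a\in\Lambda,\quad0<|a|\leqslant3L.
\end{equation}
We set
\begin{equation*}
\Lambda':=\Lambda\setminus\{0,s\},\qquad
B:=\{e\in\Lambda':\min(|e|,|e-s|)\leqslant3L\}.
\end{equation*}

\begin{lemma}\label{lm4.1}
There is a constant $c_1>0$ such that the following holds for
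$e\in\Lambda'$, $|y|<2$, $z\in4U$.
\begin{enumerate}
\item[(1)] If $|e_\perp|\leqslant c_1R^{-1/2}$, then
$|P_e|\geqslant c(|e|+|s|)$.
\item[(2)] If $|e_\perp|>c_1R^{-1/2}$ and $e\in B$, then
$|P_e|\geqslant R^{2/5}$.
\item[(3)] If $|P_e|\leqslant W$, then $e\notin B$,
$|e_\perp|>c_1R^{-1/2}$, and
$|e|\leqslant C(|s|+\sqrt{R|e_\perp|})\leqslant CR$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $e$ and $e-s$ are almost parallel to $s$, so
$|e\cdot(e-s)|\geqslant\frac12|e||e-s|\geqslant c(|e|+|s|)$. By (\ref{4.1})
we have $|\zeta\cdot e|\leqslant CR|e_\perp|\leqslant
CR|e_\perp|^2|s|\leqslant Cc_1^2|s|$. The other terms in (\ref{4.2}) are
$\Odr(1+|e|/|s|)$. This proves (1) if $c_1$ is small.

In the second case (\ref{4.4}) with $a=e$ or $a=e-s$ gives
$|\IM P_e|\geqslant cR^{9/20}-CL$. Item (3) follows from (1), (2) and the
inequality $|e|^2\leqslant C(|e||s|+R|e_\perp|)$, which is implied by
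(\ref{4.2}).
\end{proof}

By Lemmas~\ref{lm3.1} and \ref{lm4.1}, the matrix $\wM:=M(\{0,s\},B)$ is
holomorphic for $|y|<2$, $z\in4U$. Its diagonal entries $u_1$, $u_2$ and
its off-diagonal entries satisfy
\begin{equation}\label{4.5}
u_j=y_j+\Odr(|s|^{-2/5}),\qquad \wM_{0s},\ \wM_{s0}=\Odr(|s|^{-\infty}).
\end{equation}
Hence $\wf:=\det\wM=y_1y_2+o(1)$. By Cauchy's estimates, the Hessian of
$\wf(\cdot,z)$ is close to that of $y_1y_2$ for $|y|\leqslant1$. Therefore
$\wf(\cdot,z)$ has exactly one critical point $y=\varphi(z)$ in this ball.
The function $\varphi=o(1)$ is holomorphic in $4U$, and
$\nabla\varphi=\Odr(\rho^{-1})$ in $3U$.

In high dimensions many of the numbers $P_e$, $e\notin B$, may be small at
the same time. The next lemma shows that they do little harm.

\begin{lemma}\label{lm4.2}
There are a constant $K$ and a set $\Xi\subset Z$ of at most
$R^{3d-1}r^{2-2m}$ points with the following property. If $z$ belongs to
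$\Omega:=\{z\in2U:\operatorname{dist}(z,\Xi)>2r\}$ and
$|y-\varphi(z)|\leqslant R^{-K}$, then $\|A_{\Lambda'}^{-1}\|\leqslant R^K$.
\end{lemma}

\begin{proof}
Until the last step we take $y=\varphi(z)$ and write $p_b(z)$ for the
corresponding value of $P_b$.

\emph{Step 1.} Let $e\in\Lambda'$ and $|p_e(z_0)|\leqslant W$ for some
$z_0\in2U$. By Lemma~\ref{lm4.1}(3), the set
$Q_e:=\{b\in\Lambda:|b-e|\leqslant L\}$ lies in $\Lambda'$. Differentiating
(\ref{4.2}), we obtain in $3U$
\begin{equation}\label{4.6}
\nabla p_e=\eta+o(|e_\perp|),\qquad
\eta:=2e_Z+\frac{2\iu(\omega\cdot e)\xi}{\sqrt{R^2+|s|^2/4}},\qquad
|e_\perp|\leqslant|\eta|\leqslant2|e_\perp|,
\end{equation}
where $e_Z$ is the projection of $e$ on $Z$. Indeed, the terms containing
$\nabla\varphi$ are $\Odr\big((1+\sqrt{R|e_\perp|})/\rho\big)$, and this is
$o(|e_\perp|)$ because $|e_\perp|>c_1R^{-1/2}$.

Let $b=e+a\in Q_e$, so that $p_b-p_e=2(k+e)\cdot a+a^2$. If
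$|a_\perp|>R^{-3/4}$, then (\ref{4.4}) gives
\begin{equation}\label{4.7}
|\IM(p_b-p_e)|\geqslant cR^{1/5}-CL\geqslant R^{1/6}\quad\text{in }3U.
\end{equation}
Let $Q'_e$ consist of the remaining points of $Q_e$. For them
$\nabla(p_b-p_e)=\Odr(R^{-3/4}+L/\rho)=o(|e_\perp|)$. Any two of the
corresponding vectors $a$ span a parallelogram of area
$\Odr(LR^{-3/4})$ and are therefore parallel. So they are integer multiples
$ja_0$ of one lattice vector $a_0\neq0$, and $p_b$ is a quadratic
polynomial in $j$ with leading coefficient $a_0^2\geqslant c$. Consequently,
\begin{equation}\label{4.8}
\#\{b\in Q'_e:|p_b(z_0)|\leqslant t\}\leqslant C\sqrt t,\qquad t\geqslant1.
\end{equation}

\emph{Step 2.} Let $J$ be a large constant and $\varrho:=J/|e_\perp|$, so
that $c/R\leqslant\varrho\leqslant CJR^{1/2}$. The ball
$|z-z_0|<10\varrho$ lies in $3U$, and in it
\begin{equation*}
p_b(z)=p_b(z_0)+\eta\cdot(z-z_0)+o(1),\qquad b\in Q'_e.
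\end{equation*}
Put $S:=\{b\in Q'_e:|p_b(z_0)|\leqslant20J+2W\}$. By
(\ref{4.6})--(\ref{4.8}), $\#S\leqslant C\sqrt J$, and
$|p_b|\geqslant W$ in this ball for $b\in Q_e\setminus S$.

For $|z-z_0|\leqslant\varrho$ the values of $\eta\cdot(z-z_0)$ fill a disc
of radius at least $J$. We fix $J$ so large that $C\sqrt J$ discs of radius
$2W$ cannot cover it. Then there is a point $z_*$,
$|z_*-z_0|\leqslant\varrho$, at which $|p_b|\geqslant W$ for all
$b\in Q_e$.

The function $h:=\det M(S,Q_e\setminus S)$ is holomorphic and bounded by a
constant in the ball $|z-z_0|<10\varrho$, and
$\|A_{Q_e}^{-1}\|\leqslant C/|h|$. Lemma~\ref{lm3.1} bounds $A_{Q_e}^{-1}$
at $z_*$, so $|h(z_*)|\geqslant c$. By Lemma~\ref{lm3.2} and scaling,
\begin{equation}\label{4.9}
\|A_{Q_e}^{-1}\|\leqslant R^{C}
\end{equation}
for $|z-z_0|\leqslant\varrho$ outside $C(\varrho/r)^{2m-2}$ balls of radius
$2r$.

We let $z_0$ run through a maximal $\varrho$-separated subset of
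$\{z\in2U:|p_e(z)|\leqslant W\}$, and $e$ through the at most $CR^d$
vectors for which this set is non-empty. Let $\Xi$ be the set of the
centres of all the balls of radius $2r$ so obtained. Each $e$ contributes
at most $C(\rho/\varrho)^{2m}(\varrho/r)^{2m-2}\leqslant CR^{2m+2}r^{2-2m}$
centres, which gives the bound for $\#\Xi$. For $z\in\Omega$ the estimate
(\ref{4.9}) holds for every $e$ in the set
$\mathcal{R}:=\{e\in\Lambda':|p_e(z)|\leqslant W\}$.

\emph{Step 3.} Let $z\in\Omega$, $\|\psi\|=1$, and
$\varepsilon:=\|A_{\Lambda'}\psi\|$. On $\Lambda'\setminus\mathcal R$ we
have
\begin{equation}\label{4.10}
\psi=A_{\Lambda'\setminus\mathcal R}^{-1}\big(A_{\Lambda'}\psi-
V(\psi|_{\mathcal R})\big).
\end{equation}
Hence either $\varepsilon\geqslant c$, or there is $e\in\mathcal R$ with
$|\psi_e|\geqslant cR^{-d/2}$. Consider the second case. By (\ref{4.7}) and
(\ref{4.8}), $Q_e$ contains at most $C$ points of $\mathcal R$. So for some
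$t\in(L/4,3L/4)$ the shell $\big||b-e|-t\big|\leqslant2cL$ does not meet
$\mathcal R$. By (\ref{4.10}) and Lemma~\ref{lm3.1}, the norm of $\psi$ on
the shell $\big||b-e|-t\big|\leqslant cL$ is at most $C\varepsilon+\Oi$.

Let $\theta$ be the indicator of the ball $|b-e|\leqslant t$. Since $V_b$
decays rapidly, the last bound holds also for
$\|(V\theta-\theta V)\psi\|$, and thus for $\|A_{Q_e}\theta\psi\|$. As
$\|\theta\psi\|\geqslant cR^{-d/2}$, the estimate (\ref{4.9}) implies
$\varepsilon\geqslant R^{-C}$. Therefore
$\|A_{\Lambda'}^{-1}\|\leqslant R^C$.

\emph{Step 4.} Replacing $\varphi(z)$ by $y$ changes $P_b$ by at most
\begin{equation*}
C|y-\varphi(z)|(1+|b|)\leqslant C|y-\varphi(z)|(R+|p_b(z)|).
\end{equation*}
For a sufficiently large $K$ the lemma follows by the Neumann series.
\end{proof}

For $(y,z)$ as in Lemma~\ref{lm4.2} we put $M:=M(\{0,s\},\Lambda')$ and
$f:=\det M$. In this domain the equation of $F_\lambda$ is $f=0$. To
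compare $M$ with $\wM$, we introduce the vectors
\begin{equation}\label{4.11}
\psi^j:=\delta_j-A_B^{-1}\big((V\delta_j)|_B\big)=\delta_j+o(1),\qquad
j\in\{0,s\}.
\end{equation}
The vector $A\psi^j$ vanishes on $B$, and on $\{0,s\}$ it equals the column
$\wM\delta_j$. On $\Lambda'\setminus B$ its norm is $\Oi$ by
Lemma~\ref{lm3.1}. Hence
\begin{equation}\label{4.12}
M\delta_j=\wM\delta_j-V_{\{0,s\}\Lambda'}A_{\Lambda'}^{-1}
\big((A\psi^j)|_{\Lambda'}\big)=\wM\delta_j+\Oi.
\end{equation}
By Cauchy's estimates, $f(\cdot,z)$ has exactly one critical point in the
ball $|y-\varphi(z)|\leqslant R^{-K}/2$, and this point is
$\varphi(z)+\Oi$. We denote the critical value by $-g(z)$. The function $g$
is holomorphic in $\Omega$, and
\begin{equation}\label{4.13}
g(z)=-\wf(\varphi(z),z)+\Oi.
\end{equation}

Let $z\in U$ and $\operatorname{dist}(z,\Xi)>3r$. We call such a point
\emph{closed} if $g$ vanishes identically near it, and \emph{open}
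otherwise.

\begin{lemma}\label{lm4.3}
Either the closed points or the open points fill a part of $U$ of relative
measure $1-o(1)$. The same alternative holds for all the triples
$(s,\omega,t\xi)$, $t\geqslant1$.
\end{lemma}

\begin{proof}
Choose two points of $U$ independently and uniformly, and fix a ball of
radius $3r$. If the first point is at distance $t$ from its centre, the
segment joining the two points meets the ball with probability at most
$C(r/t)^{2m-1}$. Integration over the first point gives the bound
$C(r/\rho)^{2m-1}$. Since $\#\Xi\cdot r^{2m-1}\leqslant R^{-1}$, with
probability $1-o(1)$ the whole segment is at distance more than $3r$ from
$\Xi$. By the uniqueness theorem its ends are then both closed or both
open. So the relative measures $\alpha$, $\beta$ of the two sets satisfy
$\alpha^2+\beta^2\geqslant1-o(1)$ and $\alpha+\beta\leqslant1$. This proves
the first statement.

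Let $1\leqslant t\leqslant1+\rho/(2R)$, and mark with a hat the objects
associated with $t\xi$. The intersection $U\cap\widehat U$ occupies a fixed
part of each ball, and $B\subset\widehat B$. The proof of (\ref{4.12}) with
$\widehat B$ in place of $\Lambda'$ shows that the two matrices $\wM$
differ by $\Oi$ there, so $\widehat\varphi=\varphi+\Oi$. The function $f$
is the same for both triples. Hence on
$U\cap\widehat U\cap\Omega\cap\widehat\Omega$ the two critical points
coincide and $\widehat g=g$. So the two triples are of the same kind.
Repeating this step, we reach every $t\geqslant1$.
\end{proof}

We call the triple closed or open according to this alternative. We call
the vector $s$ \emph{closed} if there is a closed triple $(s,\omega,\xi)$.

\section{Curvature of an open handle}

\begin{lemma}\label{lm5.1}
If $s$ is sufficiently long and not closed, then the integral of $G^*\mu$
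over the part of $F_\lambda^{\rm reg}$ where
$|s|\leqslant|\IM k|\leqslant3|s|$ is at least $c$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Consider a triple with $|s|\leqslant R\leqslant2|s|$. It is
open. By (\ref{4.5}) we can use $u=(u_1,u_2)$ as coordinates instead of
$y$. By (\ref{4.5}) and (\ref{4.12}),
\begin{equation*}
f=u_1u_2+\Oi,\qquad g=\Oi,
\end{equation*}
and $u=\Oi$ at $y=\varphi(z)$. These estimates can be differentiated, since
the radii of all our domains are fixed powers of $R$. Let $u^*(z)$ be the
critical point of $f$. Taylor's formula gives
$f=-g+(u-u^*)\cdot H(u-u^*)$, where $H=H(u,z)$ is symmetric,
$H=H_0+\Oi$, and $H_0$ is the matrix of the form $u_1u_2$. In the
coordinates $X:=(H_0^{-1}H)^{1/2}(u-u^*)=u+\Oi$ we get
\begin{equation}\label{5.1}
f=X_1X_2-g(z).
\end{equation}

We cover the open points by balls of radius $r/4$ with bounded overlap,
centred at open points. In each of them $g\not\equiv0$, and we apply
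Lemma~\ref{lm3.3} with $t=R$ to $g$ and to its first derivatives. We find a
set $U_0\subset U$ of open points, of relative measure at least $1/2$, on
which
\begin{equation*}
g\neq0,\qquad|\nabla g|\leqslant R^C|g|^{7/8},\qquad
|\nabla^2g|\leqslant R^C|g|^{49/64}.
\end{equation*}
Hence on $U_0$ the function $\sqrt g$ and its derivatives of the first and
second order are bounded by $R^C|g|^{1/4}=\Oi$.

We split $U_0$ into countably many measurable pieces, with a holomorphic
branch of $\sqrt g$ near each, and consider the points
\begin{equation}\label{5.2}
X_1=\tau\sqrt{g(z)},\qquad X_2=\tau^{-1}\sqrt{g(z)},\qquad z\in U_0,\quad
|\tau-1|<1/2.
\end{equation}
By (\ref{5.1}) they are regular points of $F_\lambda$. Different pairs
$(z,\tau)$ give different points $k\in\CC^d$.

\emph{Step 2.} At the points (\ref{5.2}) we have $G=[\nu]$, where
\begin{equation*}
\nu:=g^{-1/2}\nabla_kf=\tau^{-1}\nabla_kX_1+\tau\nabla_kX_2-
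2\nabla_k\sqrt g.
\end{equation*}
By Step 1, the vector $\nu$ and its first derivatives in $(z,\tau)$ differ
by $\Oi$ from those of
$\nu_0:=(\tau^{-1}\nabla_ku_1+\tau\nabla_ku_2)|_{u=0}$. Since
$\nabla_ky_1=2k$ and $\nabla_ky_2=2(k+s)$, it follows from (\ref{4.5}) that
\begin{equation*}
\nu_0=2(\tau+\tau^{-1})\Big(z+\iu\omega\sqrt{z^2+|s|^2/4}\Big)+
(\tau-\tau^{-1})s+\Odr(R^{3/5}).
\end{equation*}
The remainder is holomorphic in $z\in3U$ and in $\tau$. So for $z\in U$ its
first derivatives in the variables $\hat z:=z/|s|$ and $\tau$ are
$\Odr(R^{7/10})=o(|s|)$.

We divide $\nu$ by its component along $\omega$. In the resulting affine
chart the map $G$ and its first derivatives differ by $o(1)$ from those of
the map
\begin{equation*}
(\hat z,\tau)\mapsto\frac1{\iu\sqrt{\hat z^2+1/4}}
\Big(\hat z,\ \frac{\tau^2-1}{2(\tau^2+1)}\Big).
\end{equation*}
The modulus of the Jacobian determinant of this map is
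$\frac12|\tau||\tau^2+1|^{-2}|\hat z^2+1/4|^{-(m+3)/2}$. In our range the
map is bounded and this determinant is bounded away from zero. Therefore,
the integral of $G^*\mu$ over the set (\ref{5.2}) is at least
$c(\rho/|s|)^{2m}\geqslant c|s|^{-m/5}$.

\emph{Step 3.} The pairs $(\omega,\xi/|s|)$ with
$|s|\leqslant|\xi|\leqslant2|s|$ form a compact manifold of dimension $2m$,
which up to a rotation does not depend on $s$. The pairs with admissible
$\omega$ fill at least half of it. For any constant $C$ we can thus choose
$c|s|^{m/5}$ such pairs at mutual distances at least $C|s|^{-1/10}$. If $C$
is large, then by (\ref{4.3}) the corresponding sets (\ref{5.2}) are
disjoint in $\CC^d$. On them $|s|\leqslant|\IM k|\leqslant3|s|$. It remains
to check that their union $\Sigma$ projects injectively into
$\CC^d/\Lambda$.

Let $k\in\Sigma$. At this point $\wM=\Oi$, so the vectors (\ref{4.11})
satisfy $A(k)\psi^j=\Oi$. Conversely, let $\|\psi\|\leqslant2$ and
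$A(k)\psi=\Oi$. The vector $\psi-\psi_0\psi^0-\psi_s\psi^s$ is supported in
$\Lambda'$, and by Lemma~\ref{lm4.2} it is $\Oi$. Hence
$\psi|_{\Lambda'}=o(1)$.

Suppose that also $k+b\in\Sigma$, where $b\in\Lambda$. Shifting by $b$ the
vectors (\ref{4.11}) associated with $k+b$, we obtain two solutions of
$A(k)\psi=\Oi$ of the form $\delta_b+o(1)$ and $\delta_{b+s}+o(1)$.
Therefore $\{b,b+s\}\subset\{0,s\}$, and $b=0$.
\end{proof}

\section{Proof of Theorem~\ref{th1}}

Let $\Kc(\lambda)<\infty$. By Lemma~\ref{lm5.1}, \emph{all sufficiently
long vectors $s\in\Lambda$ are closed}.

We shall use three classical facts about the operator
$-\frac{d^2}{dt^2}+v$ with a real smooth $T$-periodic potential and
discriminant $D(E)$.
\begin{enumerate}
\item[(H1)] A Bloch solution with energy $E$ and quasi-momentum $p$ exists
if and only if $D(E)=2\cos pT$. If $D(E)=\pm2$ and $D'(E)=0$, then $E$ is a
degenerate gap. The edges of the $n$th gap are within $\max|v|$ of
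$(\pi n/T)^2$ \cite[Ch.~2]{E}.
\item[(H2)] If all the gaps are degenerate, then $v$ is constant \cite{Bo}.
\item[(H3)] If $v$ is finite-gap, then
$v=\mathrm{const}-2(\ln\Theta)''$, where $\Theta$ is the restriction of a
Riemann theta function to a line. In particular, $\Theta$ is entire of
order at most two \cite{IM}, \cite{DMN}.
\end{enumerate}

In the next two lemmas a sufficiently long closed vector $s$ is fixed, and
the constants may depend on it. By Lemma~\ref{lm4.3} there is a sequence of
closed triples $(s,\omega,\xi)$ with $R\to\infty$; the symbol $o(1)$ now
refers to this limit. For each triple we pick a closed point $z$. By
(\ref{4.13}),
\begin{equation}\label{6.1}
\wf=\Oi,\qquad\nabla_y\wf=0\qquad\text{at }y=\varphi(z).
\end{equation}

\begin{lemma}\label{lm6.1}
Let $s=ns_0$, where $n\geqslant1$ and $s_0$ is a primitive vector of
$\Lambda$. Then the $n$th gap of the potential
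$v(t):=\sum_{j\in\ZZ}V_{js_0}\E^{\iu j|s_0|t}$, regarded as having the
period $T=2\pi/|s_0|$, is degenerate.
\end{lemma}

\begin{proof}
Let $\ell:=\ZZ s_0$. The operator $A_\ell$ does not depend on $z$. It is
the Fourier representation of $(-\iu\frac d{dt}+p)^2+v-E$, where
\begin{equation*}
p:=\frac{y_2-y_1}{2|s|}-\frac{|s|}2,\qquad E:=p^2-y_1.
\end{equation*}
The map $y\mapsto(p,E)$ is biholomorphic.

By (\ref{4.1}) and Lemma~\ref{lm4.1}, for large $R$ we have
$|P_e|\geqslant R^{2/5}$ on $B\setminus\ell$, while
$|P_e|\geqslant c|e|$ on $\ell\cap\Lambda'$. So the restriction of $P^{-1}$
to $B$, extended by zero, converges in norm to its restriction to
$\ell\cap\Lambda'$. By the Neumann series,
\begin{equation}\label{6.2}
\wM\to M_\infty:=M(\{0,s\},\ell\cap\Lambda')\quad\text{uniformly in }|y|<2.
\end{equation}

By (\ref{6.1}), a limit point $y_*$ of the sequence $\varphi(z)$ is both a
zero and a critical point of $\det M_\infty$. The Hessian there is
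non-degenerate, so near $y_*$ the zero set of $\det M_\infty$ consists of
two transversal curves. The function $D(E)-2\cos pT$ vanishes on both, and
therefore its gradient vanishes at $y_*$. Thus $\sin pT=0$, $D(E)=\pm2$ and
$D'(E)=0$, and by (H1) the number $E$ is a degenerate gap.

Finally, $E-|s|^2/4$ is bounded uniformly in $s$, while by (H1) all the
gaps except the $n$th are at distance at least $c|s|$ from $|s|^2/4$, with
$c$ independent of $s$.
\end{proof}

By this lemma the potential $v$ is finite-gap for each $s_0$. If $s_0$ is
sufficiently long, all its gaps are degenerate, and $v=V_0=0$ by (H2).
Hence
\begin{equation}\label{6.3}
V(x)=\sum_{j=1}^Nv_j(n_j\cdot x),
\end{equation}
where $n_j$ are pairwise non-parallel unit vectors and $v_j$ are
non-constant finite-gap potentials with zero mean. We have to show that the
vectors $n_j$ are orthogonal. Let $\Pi$ be a plane spanned by two of them.

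\begin{lemma}\label{lm6.2}
Suppose that $s\in\Pi$ lies on none of the lines $\RR n_j$ and in no other
plane spanned by two of the vectors $n_j$. Then
\begin{equation*}
I(s):=\sum_eV_eV_{s-e}\frac{e\cdot(e-s)}{|e_\perp|^2}=0.
\end{equation*}
The sum is taken over the vectors $e$ with $V_eV_{s-e}\neq0$; there are
finitely many of them, and they lie in $\Pi\setminus\RR s$.
\end{lemma}

\begin{proof}
Let $\ell:=\Lambda\cap\RR s$. By assumption, $V_e=0$ on $\ell$. So
$M_\infty=\operatorname{diag}(y_1,y_2)$ in (\ref{6.2}), and
$\varphi(z)\to0$.

Let us find the leading term of $\wM_{s0}$; all the estimates are uniform
in $|y|<2$. The numbers $a_e:=2\zeta\cdot e$ are linear in $e$ and vanish
on $\ell$. We put $\chi_e:=-V_e/a_e$ if $|e|\leqslant L$, $e\notin\ell$,
and $\chi_e:=0$ otherwise. By (\ref{4.1}) and (\ref{4.4}),
$|\chi_e|\leqslant C_nR^{-1}(1+|e|)^{-n}$ for each $n$. Let
\begin{equation*}
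\chi'_e:=-\chi_{s-e},\qquad\psi:=\delta_0+\chi,\qquad
\psi':=\delta_s+\chi',\qquad\sigma:=(A\psi)|_B,\qquad
\sigma':=(A^t\psi')|_B,
\end{equation*}
where $A^t$ is the transpose. Both $\chi$ and $\chi'$ are supported in $B$.
Hence $\psi=\psi^0+A_B^{-1}\sigma$, and a similar formula holds for $\psi'$
and $A^t$. This gives the identity
\begin{equation*}
\wM_{s0}=\psi'\cdot A\psi-\sigma'\cdot A_B^{-1}\sigma=
(V*\chi)_s+\chi'\cdot\sigma-\sigma'\cdot A_B^{-1}\sigma,
\end{equation*}
where the dot is the bilinear pairing and the star is the convolution.

By (\ref{4.2}), $\sigma_e=q_e\chi_e+(V*\chi)_e$ up to a vector of norm
$\Oi$. Thus $\|\sigma\|=\Odr(R^{-1})$, and in the same way
$\|\sigma'\|=\Odr(R^{-1})$. Since $V_e=-a_e\chi_e$ for $|e|\leqslant L$,
symmetrization gives, again up to vectors of norm $\Oi$,
\begin{equation*}
(V*\chi)_e=-\tfrac12a_e(\chi*\chi)_e,\qquad
(\chi*V*\chi)_e=-\tfrac13a_e(\chi*\chi*\chi)_e.
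\end{equation*}
Both right-hand sides vanish on $\ell$. Therefore $(V*\chi)_s$,
$\chi'\cdot(V*\chi)$ and $\sigma|_\ell$ are $\Oi$. As
$|P_e|\geqslant R^{2/5}$ on $B\setminus\ell$, Lemma~\ref{lm3.1} yields
$\|A_B^{-1}\sigma\|=\Odr(R^{-7/5})$. We arrive at
\begin{equation}\label{6.4}
\wM_{s0}=\sum_e\frac{q_eV_eV_{s-e}}{a_e^2}+o(R^{-2}).
\end{equation}
Transposition replaces $V_e$ by $V_{-e}=\overline{V_e}$, so $\wM_{0s}$ is
given by the same formula with $\overline{V_eV_{s-e}}$.

In particular, $\wM_{0s}\wM_{s0}=\Odr(R^{-4})$, and the same is true for
its gradient in $y$. Recall that $\wf=u_1u_2-\wM_{0s}\wM_{s0}$ and that
$\partial u/\partial y$ is close to the identity. The second relation in
(\ref{6.1}) gives $u=\Odr(R^{-4})$ at $y=\varphi(z)$. The first one then
gives $\wM_{0s}\wM_{s0}=\Odr(R^{-8})$ at this point.

Let $n\in\Pi$ be a unit vector orthogonal to $s$. For $e\in\Pi$ we have
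$a_e^2=(2\zeta\cdot n)^2|e_\perp|^2$, and $|\zeta\cdot n|\leqslant CR$.
Since $\varphi(z)\to0$, it follows from (\ref{6.4}) that
\begin{equation*}
|I(s)|^2+o(1)=(2\zeta\cdot n)^4\wM_{0s}\wM_{s0}=\Odr(R^{-4}).\qedhere
\end{equation*}
\end{proof}

From now on the indices $i$, $j$ run over the vectors $n_j$ lying in $\Pi$.
Let $\theta_{ij}$ be the oriented angle from $n_i$ to $n_j$, and let $w_j$
be the periodic primitive of $v_j$ with zero mean.

By (H3) the function $w_j$ is meromorphic in $\CC$, its poles are simple,
and \emph{all its residues are negative}. It has at least one pole, since
otherwise $\ln\Theta$ would be a polynomial of degree at most two and $v_j$
would be constant. The poles are non-real, and their set is periodic and
symmetric with respect to the real axis. If $t_0$ is a pole of $w_j$, we
call the complex line $n_j\cdot x=t_0$ in $\Pi\otimes\CC$ a \emph{polar
line of type} $j$.

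\begin{lemma}\label{lm6.3}
Let $x$ lie on a polar line of type $i$. Then
\begin{equation}\label{6.5}
\sum_{j\neq i}\kappa_j\frac{\cot\theta_{ij}}{\sin^2\theta_{ij}}=0,
\end{equation}
where $\kappa_j\leqslant0$ is the residue of $w_j$ at the point
$n_j\cdot x$.
\end{lemma}

\begin{proof}
Consider on $\Pi$ the function
\begin{equation*}
\Phi(x):=\sum_{i\neq j}\frac{\cos\theta_{ij}}{\sin^2\theta_{ij}}\,
w_i(n_i\cdot x)\,w_j(n_j\cdot x),
\end{equation*}
the sum being over ordered pairs. If $e=\alpha n_i$ and $s-e=\beta n_j$,
then $e\cdot(e-s)=-\alpha\beta\cos\theta_{ij}$ and
$|e_\perp||s|=|\alpha\beta\sin\theta_{ij}|$. So for $s$ as in
Lemma~\ref{lm6.2} the Fourier coefficient of $\Phi$ at $s$ equals
$|s|^{-2}I(s)=0$. All the other vectors of $\Lambda\cap\Pi$, including the
short ones, lie on finitely many distinct lines through the origin, among
which are the lines $\RR n_j$. Let $\mathcal D$ be the product of the
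derivatives in the directions perpendicular to these lines, each taken
once. Then $\mathcal D\Phi=0$ on $\Pi$, and by analytic continuation on
$\Pi\otimes\CC$.

Take orthonormal coordinates $(t,t')$ with $t=n_i\cdot x$, so that
$n_j\cdot x=t\cos\theta_{ij}+t'\sin\theta_{ij}$. Near a generic point of
the polar line $t=t_0$ the singular part of $\Phi$ is a non-zero multiple
of
\begin{equation*}
\frac{\Psi(t')}{t-t_0},\qquad\Psi(t'):=\sum_{j\neq i}
\frac{\cos\theta_{ij}}{\sin^2\theta_{ij}}\,
w_j(t_0\cos\theta_{ij}+t'\sin\theta_{ij}).
\end{equation*}
One factor of $\mathcal D$ is $\partial_{t'}$, and every other factor
contains $\partial_t$ with a non-zero coefficient. Hence the coefficient of
the highest power of $(t-t_0)^{-1}$ in $\mathcal D\Phi$ is a non-zero
multiple of $\Psi'$. So $\Psi$ is constant. Its residues vanish, and this
is (\ref{6.5}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
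The map $x\mapsto\IM x$ sends the polar lines onto the real lines
$\{x\in\Pi: n_j\cdot x=\IM t_0\}$. These form an arrangement $\mathcal A$
which is locally finite, is symmetric with respect to the origin, and
contains lines of every type. No line of $\mathcal A$ passes through the
origin.

Suppose that a line $l\in\mathcal A$ of type $i$ is crossed at a point $a$
by a non-perpendicular line of type $j$. Two polar lines over them meet at
a point $x$ with $\IM x=a$. By (\ref{6.5}), through $x$ there passes a
polar line of a type $j'$ with $\cot\theta_{ij}\cot\theta_{ij'}<0$. Thus
\emph{each of the four open quadrants formed by $l$ and its perpendicular
at $a$ contains a ray of a line of $\mathcal A$ through $a$}.

Assume that two of the vectors $n_j\in\Pi$ are not orthogonal. Then some
non-perpendicular lines of $\mathcal A$ cross. Let $a$ be a point of such a
crossing nearest to the origin. The lines through $a$ divide $\Pi$ into
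sectors; let $l$, $l'$ bound the sector containing the origin. The line $l$
is crossed at $a$ by a non-perpendicular line. This is clear if only two
lines pass through $a$, and otherwise it holds because at most one of them
is perpendicular to $l$. By the above property, the sector is acute.

The lines $l$, $l'$, $-l$, $-l'$ belong to $\mathcal A$ and bound a
parallelogram with centre at the origin and an acute angle at $a$. Its
obtuse vertices are crossings of non-perpendicular lines, and they are
nearer to the origin than $a$. This contradiction shows that the vectors
$n_j\in\Pi$ are orthogonal. Since $\Pi$ was any plane spanned by two of the
vectors in (\ref{6.3}), the theorem is proved.
\end{proof}

\section{Proof of Theorem~\ref{th2}}

Let (1) hold. We complete the vectors $n_j$ to an orthonormal basis and put
$x_j:=n_j\cdot x$. The frequencies of different summands in (\ref{2.1}) lie
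on different lines, so each summand is $\Gamma$-periodic. Hence for
$j\leqslant N$ we have $n_j\cdot\Gamma=T_j\ZZ$, where $T_j$ is a period of
$v_j$, and $2\pi n_j/T_j\in\Lambda$.

For $j\leqslant N$ let $Y_j$ be the smooth affine hyperelliptic spectral
curve of $v_j$. The energy $E_j$ is a regular function on $Y_j$. The
quasi-momentum $p_j$ is defined modulo $2\pi/T_j$ and has a rational
differential, and $(E_j,p_j)$ runs through all the pairs for which a Bloch
solution exists \cite{DMN}. For $j>N$ we take $Y_j:=\CC$ with the
coordinate $p_j$ and $E_j:=p_j^2$. Products of Bloch solutions show that
\begin{equation*}
k=\sum_jp_jn_j,\qquad\lambda=c+\sum_jE_j
\end{equation*}
defines a map of $Y_1\times\dots\times Y_d$ into the Bloch variety.

This map is onto. Indeed, the solutions corresponding to a given point
$(k,\lambda)$ form a finite-dimensional space. It is invariant under the
operators $-\partial_j^2+v_j(x_j)$ and the shifts by $T_jn_j$ for
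$j\leqslant N$, and under $\partial_j$ for $j>N$. These operators commute
and thus have a common eigenfunction. Its eigenvalues determine a point of
$Y_1\times\dots\times Y_d$. The eigenfunction equals
$\exp(\iu\sum p_jx_j)$ times a $\Gamma$-periodic function, so this point is
mapped to $(k,\lambda)$. This proves (2). Restricting the map to the
regular part of the hypersurface $c+\sum E_j=\lambda$, we obtain (3).

Clearly, (3) implies (4). Let (2) hold. For almost every $\lambda$ the
corresponding fibre of $\lambda\circ\pi$ is smooth of dimension $d-1$, and
by the coarea formula its image has full measure in $F_\lambda$. So (2)
also implies (4).

Let (4) hold. The points where $\pi$ has rank less than $d-1$ are mapped to
a set of measure zero. At the other points of
$\pi^{-1}(F_\lambda^{\rm reg})$ the map $G\circ\pi$ is given by the maximal
minors of the matrix of the forms $\pi^*dk_j$, and is therefore rational. A
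rational map between varieties of the same dimension has finite degree,
possibly zero. Hence $\Kc(\lambda)\leqslant\int_Y(G\circ\pi)^*\mu<\infty$,
which is (5). Finally, (5) implies (1) by Theorem~\ref{th1}. \qed

\section{Examples}

\textbf{1. Entire and non-analytic potentials.} By (H3), a non-constant
potential of the form (\ref{2.1}) is real-analytic and has complex poles.
So if a real smooth periodic potential is not real-analytic, or is a
non-constant trigonometric polynomial, then all its Fermi varieties have
infinite total curvature.

\textbf{2. Three Lam\'e waves.} Let $\wp$ be the Weierstrass function with
the periods $1$ and $2\iu\beta$, $\beta>0$, and let
\begin{equation*}
V(x)=4\sum_{1\leqslant i<j\leqslant3}\wp(x_i-x_j+\iu\beta),\qquad
x\in\RR^3.
\end{equation*}
Without the shifts by $\iu\beta$ this is the algebraically integrable
Calogero--Moser potential \cite{CEO}. With the shifts it is real and
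smooth, and each of its three summands is a one-gap potential. Their
directions are not orthogonal, so $\Kc(\lambda)=\infty$ for every
$\lambda$. Thus the conclusion of Lemma~\ref{lm6.1} alone does not imply
that the curvature is finite.

\textbf{3. A complex potential.} Let
$V(x)=\E^{\iu a\cdot x}+\E^{\iu b\cdot x}$, where $a,b\in\Lambda$ are
neither parallel nor orthogonal. As for the one-dimensional potentials of
\cite{Ga}, the matrix $A(k)$ is triangular, and all the Fermi varieties
coincide with those of the zero potential. They are algebraic, although $V$
does not separate in orthogonal coordinates.

\end{document}
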